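# Which Lévy white noises can drive the stochastic heat equation?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension, the Lévy white noises $\dot L$ for which $\partial_tu=\frac12\Delta u+\sigma(u)\dot L$ on $\mathbb R^d$ has a solution for every Lipschitz $\sigma$. For $d\ge3$, the sharp condition on the small jumps is $\int_{|z|\le\epsilon}|z|^{1+2/d}\nu(dz)=o(1/\log(1/\epsilon))$. At the borderline there is a phase transition in the coupling constant. We also prove uniqueness for heavy-tailed noise on $\mathbb R^d$, which was open even for stable noise in dimension one.

## 1. Introduction

Dalang and Humeau [5], completing a result of Fageot, Amini and Unser [7], proved that a Lévy white noise is a tempered distribution if and only if its large jumps have a moment of some positive order. One of their motivations was the study of stochastic PDEs. We give a necessary and sufficient condition on the noise for the solvability of

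$$\partial_tu=\tfrac12\Delta u+\sigma(u)\dot L\quad\text{on }(0,\infty)\times\mathbb R^d,\qquad u(0,\cdot)=u_0. \tag{1.1}$$

Throughout, $\sigma$ is globally Lipschitz and $u_0$ is bounded, measurable and deterministic.

### Setting

The noise is

$$L(dt,dx)=b\,dt\,dx+c\,W(dt,dx)+\int_{|z|\le1}z\,\tilde J(dt,dx,dz)+\int_{|z|>1}z\,J(dt,dx,dz).$$

Here $W$ is Gaussian white noise, $J$ is an independent Poisson measure with intensity $\bar J=dt\,dx\,\nu(dz)$ for a Lévy measure $\nu$, and $\tilde J=J-\bar J$. The pair $(W,J)$ is adapted to a filtration $(\mathcal F_t)$, and its increments after time $t$ are independent of $\mathcal F_t$.

Put $\Phi_q(r)=|r|^q\wedge|r|$. A predictable field $H$ is *integrable* if each term of $\int H\,dL$ makes sense, in that

$$\int(|H|+c^2H^2)\,dt\,dx+\int_{|z|\le1}\Phi_2(Hz)\,d\bar J+\int_{|z|>1}|Hz|\,dJ<\infty\quad\text{a.s.} \tag{1.2}$$

Let $p(t,x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}1_{t>0}$, let $P_t$ be the heat semigroup, and let $*$ denote space-time convolution.

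A predictable $u$ is a *mild solution* if, for every $\xi=(t,x)$ with $t>0$, the field $p(\xi-\cdot)\sigma(u)$ is integrable and

$$u(\xi)=P_tu_0(x)+p*(\sigma(u)L)(\xi)\quad\text{a.s.}$$

It is a *distributional solution* if $u\in L^1_{\rm loc}([0,\infty)\times\mathbb R^d)$ a.s., $\sigma(u)$ is integrable on bounded sets, and for each $\phi\in C_c^\infty(\mathbb R^d)$, a.s. for almost every $t$,

$$\langle u(t),\phi\rangle=u_t(\phi):=\langle u_0,\phi\rangle+\int_0^t\langle u(s),\tfrac12\Delta\phi\rangle ds+\int_0^t\!\!\int\phi\,\sigma(u)\,dL. \tag{1.3}$$

A *solution* is a field that is both. No moment or growth assumption is made. Uniqueness is understood up to modification.

### Previous results

- For Gaussian noise, solutions exist only when $d=1$ (Walsh [13]).
- Saint Loubert Bié [12] proved existence and uniqueness when $\int_{\mathbb R}|z|^q\nu(dz)<\infty$ for a single $q<1+2/d$. This excludes all stable noises. Balan [1] treated stable noise on bounded domains.
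- For general Lipschitz $\sigma$ on $\mathbb R^d$, the best existence theorem is Chong's [4]. It assumes $\int_{|z|\le1}|z|^q\nu(dz)+\int_{|z|>1}|z|^r\nu(dz)<\infty$, with $q<1+2/d$ and $r>q/(2+2/d-q)$. It leaves uniqueness open. Jiménez [8, 9] records that uniqueness was still open in October 2026, even for stable noise.
- For $\sigma(u)=\beta u$ and positive jumps, Berger and Lacoin [3] found condition (L) below. Berger, Chong and Lacoin [2] then proved existence under (L) and, for $d\ge2$, under
$$\int_0^1z^{1+2/d}\log(1/z)\,\nu(dz)<\infty. \tag{1.4}$$
They showed that (1.4) is optimal for $d=2$ and close to optimal for $d\ge3$, and proved uniqueness for this linear equation under stronger assumptions. The sharp condition for $d\ge3$ was not known.

### New results

Define

$$\Theta=\limsup_{\epsilon\downarrow0}\ \log(1/\epsilon)\int_{|z|\le\epsilon}|z|^{1+2/d}\,\nu(dz),$$

and define $\Theta_+$ in the same way using only $z>0$. Consider the following conditions.

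**(L)** $\int_{|z|>1}(\log|z|)^{d/2}\nu(dz)<\infty$.

**(S)** If $d=2$: $c=0$ and $\int_{|z|\le1}z^2\log(1/|z|)\,\nu(dz)<\infty$. If $d\ge3$: $c=0$ and $\Theta=0$. If $d=1$, there is no condition.

**Theorem 1 (existence).** Equation (1.1) has a solution for every Lipschitz $\sigma$ and every bounded $u_0$ if and only if (L) and (S) hold.

**Theorem 2 (uniqueness).** Assume (L). Suppose that $\int_{|z|\le1}|z|^q\nu(dz)<\infty$ for some $q\in[1,2]$ with $q<1+2/d$, and that $c=0$ if $q<2$. Then exactly one mild solution satisfies

$$\int_0^T\!\!\int|u(t,x)|^qe^{-\epsilon|x|^2}dx\,dt<\infty\quad\text{a.s., for all }T,\epsilon>0. \tag{1.5}$$

It is unique among *all* mild solutions if $d=1$, or if $q=1$, or if $L$ is $\alpha$-stable with $\alpha<1+2/d$.

**Theorem 3 (the borderline).** For $d\ge3$ there are constants $0<\underline\theta\le\overline\theta<\infty$, depending only on $d$, with the following properties. Let $\beta>0$.

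(a) If (L) holds, $c=0$, $\operatorname{Lip}(\sigma)\le\beta$ and $\beta^{1+2/d}\Theta<\underline\theta$, then (1.1) has a solution.

(b) If $\sigma(u)=\beta u$ and $\beta^{1+2/d}\Theta_+>\overline\theta$, then (1.1) has no distributional solution unless $u_0=0$ a.e.

The same bounds govern the continuum directed polymer of [2, 3]. For $\nu$ carried by $(0,1)$, its truncated partition function is

$$Z^a_\beta=e^{-\beta\int_{[a,1)}z\,\nu(dz)}\sum_{k\ge0}\ \sum\ \prod_{i=1}^k\beta z_i\,p(\xi_i-\xi_{i-1}),\qquad \xi_0=0.$$

The inner sum runs over time-ordered jumps $(\xi_i,z_i)$ in $[0,1]\times\mathbb R^d$ with $z_i\ge a$. As $a\downarrow0$, this is a positive martingale of mean one. Let $Z_\beta$ be its limit.

**Corollary 4.** Let $d\ge3$. If $\beta^{1+2/d}\Theta<\underline\theta$, then $EZ_\beta=1$. If $\beta^{1+2/d}\Theta>\overline\theta$, then $Z_\beta=0$ a.s.

For example, $\nu(dz)=z^{-2-2/d}(\log\frac1z)^{-2}dz$ near $0$ has $\Theta=1$. The polymer is then nondegenerate for small $\beta$ and degenerate for large $\beta$. Dividing this density by $\log\log\frac1z$ gives $\Theta=0$, although (1.4) fails. So (1.4) is not necessary when $d\ge3$.

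We do not find the exact critical constant. We also do not prove uniqueness when the small jumps have no moment of order below $1+2/d$.

### Method

We dominate the nonlinear Picard iterates by sums over chains in independent Poisson clouds, and compare each chain with its best subchain. The underlying decoupling inequality is classical [10]. Decoupling and a partition of the integration domain were applied to the linear equation in [2]. The energy–entropy argument of Section 4 and the Brownian spine of Section 6 follow ideas of [3]. The rule by which we merge clusters of jumps resembles the recursion of Derrida and Retaux [6].

The letter $C$ denotes constants that may change from line to line, and $C_*$ denotes a.s. finite random constants.

## 2. Decoupling

Multiplying $L$ by $\beta$ multiplies $\Theta$ and $\Theta_+$ by $\beta^{1+2/d}$. We may therefore assume $\operatorname{Lip}(\sigma)\le1$, and $\beta=1$ in Theorem 3 and Corollary 4.

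Passing to $u(Tt,\sqrt Tx)$ multiplies the jumps by $T^{-d/2}$ and their intensity by $T^{1+d/2}$. This preserves $\Theta$ and all our hypotheses. So it suffices to prove uniqueness, and convergence of the Picard iterates, for $t\le1$.

Fix $\eta\in(0,1]$ and call a jump *large* if $|z|>\eta$. Write

$$L=M+b_\eta\,dt\,dx+\sum_{\rm large}z_i\delta_{\xi_i},\qquad M=cW+\int_{|z|\le\eta}z\,\tilde J,$$

and put

$$\Lambda_1=\sum_{\rm large}|z_i|\delta_{\xi_i},\qquad\Lambda=(1+|b_\eta|)\,dt\,dx+\Lambda_1.$$

Let $\mathcal B$ be the $\sigma$-field generated by all the large jumps, and let $\hat E=E[\,\cdot\mid\mathcal B]$. As in [4], stochastic convolutions are taken in predictable versions. We use three facts.

**(F1)** $M$ is also a Lévy noise for the filtration $\mathcal F_t\vee\mathcal B$. Hence martingale inequalities for $M$ hold under $\hat E$.

**(F2)** If $G\ge0$ is predictable, there is a predictable $g$ with $g(\zeta)=\hat E\,G(\zeta)$ for every $\mathcal B$-measurable random point $\zeta$. Indeed, if $A\in\mathcal F_s$, then $P(A\mid\mathcal B)$ depends only on the large jumps up to time $s$. A monotone class argument does the rest. We write $g=\hat EG$.

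**(F3)** An inequality between predictable fields that holds a.s. at each point holds a.s. $\Lambda$-almost everywhere. This follows from the compensation formula.

Let $Q_1,Q_2,\dots$ be independent copies of the quadratic variation measure

$$[M]=c^2dt\,dx+\sum_{|z_i|\le\eta}z_i^2\delta_{\xi_i},$$

independent of everything else. The expectation $\hat E$ averages over them too. For a fixed point $\xi$, set $\|f\|_0=|f(\xi)|$ and define recursively

$$S_j(\zeta,\xi)=\|p(\cdot-\zeta)\|_j,\qquad\|f\|_{j+1}^2=\int f(\zeta)^2S_j(\zeta,\xi)^2\,Q_{j+1}(d\zeta).$$

Let $K_j(\xi-\zeta)=ES_j(\zeta,\xi)$, so that $K_0=p$. These kernels are finite whenever we use them.

**Lemma 2.1.** There is a universal $C_0\ge1$ with the following property. If $p(\zeta-\cdot)H$ is integrable for every $\zeta$, and $h=\hat E|H|$, then

$$\hat E\|p*(HL)\|_j\le C_0\,\hat E\|H\|_{j+1}+K_j*(h\Lambda)(\xi).$$

*Proof.* The drift and the large jumps give the last term, by Minkowski's inequality and (F2).

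For the martingale part, condition on $\mathcal B$ and $Q_1,\dots,Q_j$. Then $\|\cdot\|_j$ is the norm of a fixed $L^2$ space, and $p*(HM)$ is the integral of the vector $H(\zeta)p(\cdot-\zeta)$ against $M(d\zeta)$. Davis's inequality states that $E\sup\|X\|\le CE[X]_\infty^{1/2}$ for Hilbert-valued local martingales starting at zero [11]. It bounds the expected norm by

$$C\,E\Big(\int H^2S_j^2\,d[M]\Big)^{1/2}.$$

When this is finite, the vector integral exists and agrees almost everywhere with the scalar integrals.

It remains to replace $[M]$ by $Q_{j+1}$, and only the jump part matters. Let $G\ge0$ be predictable and let $J'$ be an independent copy of $J$. Put

$$X=\int G\,dJ,\qquad X'=\int G\,dJ',\qquad Y_\lambda=\int(G\wedge\lambda)\,d\bar J.$$

Stopping when the last integral reaches $\lambda$ gives $E(X\wedge\lambda)\le2E(Y_\lambda\wedge\lambda)$. The Laplace functional of $J'$ gives

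$$E(X'\wedge\lambda)\ge\lambda E(1-e^{-X'/\lambda})\ge\lambda E(1-e^{-Y_\lambda/2\lambda})\ge\tfrac14E(Y_\lambda\wedge\lambda).$$

Integrating against $\lambda^{-3/2}d\lambda$ yields $E\sqrt X\le8E\sqrt{X'}$. ∎

## 3. Small jumps

Suppose first that $q$ is as in Theorem 2. Put $m=c^2+\int_{|z|\le1}|z|^q\nu(dz)$ and $\kappa=1-d(q-1)/2>0$. Since $p(t,x)^q=C\,t^{\kappa-1}p(t/q,x)$, the beta integral gives

$$(p^q)^{*(j+1)}(t,x)=\frac{C^j\,\Gamma(\kappa)^{j+1}}{\Gamma((j+1)\kappa)}\,t^{j\kappa}p(t,x)^q. \tag{3.1}$$

Also $ES_j(0,\cdot)^q\le m^j(p^q)^{*(j+1)}$. This is a direct computation if $q=2$, and follows from subadditivity of $r^{q/2}$ otherwise. Thus

$$\big(ES_j(0,\xi)^q\big)^{1/q}\le\epsilon_j\,t^{j\kappa/q}p(\xi),\qquad\text{where }\epsilon_j^{1/j}\to0. \tag{3.2}$$

The next estimate does not require such a $q$.

**Proposition 3.1.** Assume (S), or assume that $d\ge3$, $c=0$ and $\Theta<\underline\theta$, where $\underline\theta=\underline\theta(d)>0$ is small enough. Then, for small $\eta$,

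$$K_k(\xi)\le C\,(2C_0)^{-k}p(\xi)\qquad\text{for all }k\ge0\text{ and }t\le1.$$

*Proof.* For $d=1$, use (3.2) with $q=2$. Let $d\ge2$. All jumps in this proof satisfy $|z|\le\eta$.

**Step 1: reduction to an integral over times.** A chain $\gamma$ is a sequence $(t_i,x_i,z_i)_{1\le i\le k}$ with $0<t_1<\dots<t_k<t$. Put $\xi_i=(t_i,x_i)$, $\xi_0=0$ and $\xi_{k+1}=\xi$. Let $\Delta_i=t_{i+1}-t_i$ and $\ell_i=|z_i|^{2/d}$, and define

$$w(\gamma)=\prod_{i=1}^k|z_i|\prod_{i=0}^kp(\xi_{i+1}-\xi_i),\qquad R(\gamma)=\frac{\prod_{i=1}^k\ell_i}{\prod_{i=0}^k\Delta_i}.$$

Then $S_k(0,\xi)^2=\sum_\gamma w(\gamma)^2$, where the $i$-th point of $\gamma$ is taken from the $i$-th of $k$ independent Poisson clouds.

Let $\gamma^*$ maximize $R$ among the $2^k$ subchains of $\gamma$, with a fixed rule for ties. Put $R^*(\gamma)=R(\gamma^*)$. The indices kept in $\gamma^*$ do not depend on the spatial positions. Define $A_0=1$ and

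$$A_k=\int_{0<t_1<\dots<t_k<t}(R/R^*)^{d/2}\prod_{i=1}^kdt_i\,|z_i|\,\nu(dz_i).$$

Let $X$ be the sum of $w(\gamma')$ over all chains $\gamma'$ that use some subset of the clouds, in order, and satisfy $R(\gamma')=R^*(\gamma')$. Let $Y=\sum_\gamma w(\gamma)^2/w(\gamma^*)$. Every $\gamma^*$ is counted in $X$, so $S_k^2\le XY$. The semigroup property gives

$$EX\le p(\xi)\sum_j\binom kjA_j.$$

To bound $EY$, use $p(s,y)^2=(4\pi s)^{-d/2}p(s/2,y)$. Integrating out the positions of the discarded points gives

$$\int w(\gamma)^2\prod_{\rm discarded}dx_i\le w(\gamma^*)^2\,(R/R^*)^{d/2}\prod_{\rm discarded}|z_i|.$$

Dividing by $w(\gamma^*)$ and integrating the remaining variables gives $EY\le p(\xi)A_k$. By Cauchy–Schwarz,

$$K_k(\xi)\le p(\xi)\Big(A_k\sum_j\binom kjA_j\Big)^{1/2}. \tag{3.3}$$

**Step 2: a tree.** Set $\ell_0=\ell_{k+1}=1$. Split $\{0,\dots,k+1\}$ at its largest time gap, and repeat within each part. This produces one of at most $4^k$ binary trees with leaves $0,\dots,k+1$. Each internal node $v$ has a gap $\Delta_v$ and two children $v',v''$. Starting from the leaves, define

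$$\ell_v=\max\Big(\ell_{v'},\ell_{v''},\frac{\ell_{v'}\ell_{v''}}{\Delta_v}\Big),\qquad\pi_v=\frac{\ell_{v'}\ell_{v''}}{\Delta_v\ell_v}=\min\Big(1,\frac{\ell_{v'}\wedge\ell_{v''}}{\Delta_v}\Big).$$

For a leaf, put $I_i=\{i\}$. Put $I_v=I_{v'}\cup I_{v''}$ if $\pi_v=1$. Otherwise let $I_v$ be the set belonging to the child with the larger $\ell$. Since $\Delta_v\le1$, a child with $\ell\ge1$ is never discarded. So $I_{\rm root}$ contains $0$ and $k+1$, and defines a subchain.

By induction, $\ell_v$ equals $\prod_{i\in I_v}\ell_i$ divided by one factor for each two consecutive elements of $I_v$, namely the largest gap between them. If $j$ points lie between two such elements, their distance in time is at most $j+1\le2^j$ times that gap. Hence $\ell_{\rm root}\le2^kR^*$. The product $\prod_v\pi_v$ telescopes to $R/\ell_{\rm root}$. Therefore

$$R/R^*\le2^k\prod_v\pi_v. \tag{3.4}$$

**Step 3: integrating the gaps.** Write $\bar a=a\wedge1$. For $a\ge a'>0$, splitting the integral at $\Delta=\bar a'$ gives

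$$\int_0^1\Big(1\wedge\frac{a'}\Delta\Big)^{d/2}\Big(1\wedge\max\Big(a,\frac{aa'}\Delta\Big)\Big)d\Delta\le3\bar a\bar a'\times\begin{cases}1+\log(1/\bar a),&d\ge3,\\1+\log(1/\bar a'),&d=2.\end{cases} \tag{3.5}$$

Indeed, the first piece equals $\bar a\bar a'(1+\log(1/\bar a))$. The second is at most $2\bar a\bar a'$ if $d\ge3$, and equals $\bar a\bar a'\log(1/\bar a')$ if $d=2$.

Fix a tree. Use its $k$ non-root gaps as integration variables, and let each range over all of $(0,1)$. Bound $\pi_{\rm root}$ by $1$, and insert the factors $\bar\ell_v$ of the root's two children, both of which equal $1$. Now integrate from the top of the tree down. At each node, (3.5) replaces $\pi_v^{d/2}\bar\ell_v$ by $3\bar\ell_{v'}\bar\ell_{v''}$ times a logarithmic factor.

We bound that factor in terms of the leaves. Put $n_i=1+\log(1/\ell_i)$.

- If $d\ge3$, the node with gap $\Delta_i$ has $a\ge\ell_i\vee\ell_{i+1}$. Its factor is at most $n_i\wedge n_{i+1}$.
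- If $d=2$, view the tree as a tournament in which the leaf with the larger $\ell_i$ advances. The factor at a node is at most the $n_i$ of the leaf eliminated there, and each leaf is eliminated at most once.

Let $\mu(dz)=|z|^{1+2/d}1_{|z|\le\eta}\,\nu(dz)$. With $C$ depending only on $d$, we obtain

$$A_k\le C^k\int\prod_{i=1}^k(n_{i-1}\wedge n_i)\,\mu(dz_i)\quad(d\ge3),\qquad A_k\le\Big(C\int n\,d\mu\Big)^k\quad(d=2).$$

**Step 4: a Hardy inequality.** For $d\ge3$, let $\theta=\sup_{s>0}s\,\mu\{n\ge s\}$. As $\eta\downarrow0$, $\theta$ tends to $2\Theta/d$. For every $r\ge1$,

$$\int(r\wedge n)\sqrt n\,d\mu\le\theta\int_0^r\tfrac32s^{-1/2}ds+\theta\int_r^\infty\tfrac r2s^{-3/2}ds=4\theta\sqrt r.$$

Insert the factor $\sqrt{n_k}\ge1$ and integrate $z_k,\dots,z_1$ in turn. Since $n_0=1$, this gives $A_k\le(C_1\theta)^k$ with $C_1=C_1(d)$. For $d=2$, the same bound holds with $\theta=\int n\,d\mu$, which tends to $0$ with $\eta$.

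In both cases, our hypotheses let us choose $\eta$ so that $2C_1\theta\le(2C_0)^{-2}$. Then (3.3) gives $K_k\le(2C_1\theta)^{k/2}p\le(2C_0)^{-k}p$. ∎

## 4. Large jumps

**Lemma 4.1.** Assume (L). For every $C$ and every $\xi=(t,x)$ with $t>0$, almost surely

$$\sum_{r\ge1}C^r\sum e^{|x-x_1|^2/8t}\prod_{i=1}^r|z_i|\,p(\xi_{i+1}-\xi_i)<\infty. \tag{4.1}$$

The inner sum is over chains of large jumps with $0<t_1<\dots<t_r<t$, and $\xi_{r+1}=\xi$.

*Proof.* Let $\mathcal E=\sum_i|x_{i+1}-x_i|^2/(t_{i+1}-t_i)$ be the energy of a chain. By Cauchy–Schwarz, it does not increase on passing to a subchain. In particular, $\mathcal E\ge|x-x_1|^2/t$.

The set of $r$-chains with $\mathcal E\le A$ has Lebesgue measure at most $(CA^{d/2}r^{-d-1})^r$. To see this, bound its indicator by $e^{r-r\mathcal E/A}$, integrate in space, and use $\prod(t_{i+1}-t_i)\le(t/r)^r$.

Say that a jump has class $j\ge0$ if $2^j\le\log|z|<2^{j+1}$. Write the intensity of class $j$ as $a_j2^{-jd/2}$. By (L), $\sum a_j<\infty$. Let $r=\lceil2^{(m-j)/2}/112\rceil$. The probability that some chain with $\mathcal E\le2^m$ contains $r$ jumps of class $j$ is at most

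$$1\wedge\big(Ca_j2^{(m-j)d/2}r^{-d-1}\big)^r\le C'a_j2^{-|m-j|/2}.$$

This is summable in $(j,m)$. So a.s., for all large $m$, a chain with $\mathcal E\le2^m$ has at most $2^{(m-j)/2}/112$ jumps of each class $j\le m$, and none of higher class. Summing over $j$, we see that every $r$-chain satisfies

$$\sum_i\log|z_i|\le C_*+r+\mathcal E/8.$$

The summand in (4.1) is therefore at most $C_*C^r\prod_ip(2(t_{i+1}-t_i),x_{i+1}-x_i)$. Without the factor $C_*$, the sum of these terms has expectation $\sum_r(C't)^r/r!<\infty$. ∎

For a constant $C\ge1$, let $U$ be the minimal nonnegative solution of

$$U=C+C\,p*(U\Lambda),$$

obtained by iteration. Since $p^{*n}=t^{n-1}p/(n-1)!$, summing over the Lebesgue part of $\Lambda$ only replaces $p$ by $e^{C't}p$. So Lemma 4.1 shows that $U(\xi)<\infty$ a.s. for every $\xi$. Taking $\xi=(t',0)$ with $t'$ large gives

$$\int_{[0,T]\times\mathbb R^d}e^{-\epsilon|y|^2}U\,d\Lambda<\infty\quad\text{a.s., for all }T,\epsilon>0. \tag{4.2}$$

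## 5. Existence and uniqueness

### Proof of sufficiency in Theorem 1, and of Theorem 3(a)

Choose $\eta$ as in Proposition 3.1. Define

$$u^{(0)}=P_tu_0,\qquad u^{(k+1)}=u^{(0)}+p*(\sigma(u^{(k)})L).$$

Put $H_0=\sigma(u^{(0)})$, $H_k=\sigma(u^{(k)})-\sigma(u^{(k-1)})$ and $h_k=\hat E|H_k|$. Then $|H_{k+1}|\le|p*(H_kL)|$.

The field $H_0$ is bounded, and $1=\int p(\cdot-(0,y))\,dy$ at positive times. By Minkowski's inequality,

$$\hat E\|H_0\|_j\le C\int K_j(t,y)\,dy\le C(2C_0)^{-j}.$$

Apply Lemma 2.1 $k$ times. For $j\in\{0,1\}$ this gives

$$\begin{aligned}\hat E\|H_k\|_j&\le C_0^k\hat E\|H_0\|_{j+k}+\sum_{i<k}C_0^iK_{j+i}*(h_{k-1-i}\Lambda)\\&\le C2^{-k}+C\sum_{i<k}2^{-i}\,p*(h_{k-1-i}\Lambda).\end{aligned}$$

Sum over $k\le n$ and use induction on $n$, together with (F3). For a suitable constant in the definition of $U$, we get

$$\sum_kh_k\le U,\qquad\sum_k\hat E\|H_k\|_1\le U,\qquad\sum_kp*(h_k\Lambda)\le U. \tag{5.1}$$

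Finiteness of $\hat E\|H\|_1+p*(h\Lambda)(\xi)$ implies (1.2) for $p(\xi-\cdot)H$. Here we use that a Poisson sum $\int f^2dJ'$ has a finite moment of order $1/2$ only if $\int\Phi_2(f)\,d\bar J<\infty$. So the same induction shows that each iterate is well defined.

By (5.1) and Lemma 2.1 with $j=0$, the iterates converge a.s. at each point to a predictable field $u$. By the same bounds, the series $\sigma(u)=\sum H_k$ can be integrated term by term. Hence $u$ is a mild solution. The iterates do not depend on $\eta$ or on the rescaling, so $u$ is defined for all times.

Finally, (5.1) and the proof of Lemma 2.1 give

$$\hat E\Big(\int p(\xi-\cdot)^2\sigma(u)^2d[M]\Big)^{1/2}+\hat E\,p*(|\sigma(u)|\Lambda)(\xi)\le CU(\xi).$$

The right side is locally integrable in $\xi$, by (4.2). We may therefore integrate the mild equation against $(-\partial_t-\frac12\Delta)\varphi$, for a space-time test function $\varphi$, and apply the stochastic Fubini theorem. This gives (1.3). ∎

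### Proof of Theorem 2

The hypotheses imply (S), so the solution $u$ above exists.

**The solution satisfies (1.5).** Let $f_0=\sup|H_0|$ and $f_k=(\hat E|u^{(k)}-u^{(k-1)}|^q)^{1/q}$. The Burkholder–Davis–Gundy and Minkowski inequalities give

$$f_{k+1}\le\mathcal Tf_k+p*(f_k\Lambda),\qquad\mathcal Tf=C(p^q*f^q)^{1/q}.$$

The operator $\mathcal T$ is monotone and sublinear. By (3.1), $\mathcal T^j(p*\lambda)\le C2^{-j}p*\lambda$ on $\{t\le1\}$ for every positive measure $\lambda$. The iteration that led to (5.1) now gives $(\hat E|u|^q)^{1/q}\le CU$.

The norm of $p(\cdot-(s,y))$ in $L^q([0,1]\times\mathbb R^d,e^{-\epsilon|x|^2}dt\,dx)$ is at most $Ce^{-\epsilon'|y|^2}$ for some $\epsilon'>0$. By (4.2), $U$ belongs to this space a.s. This proves (1.5).

**A larger uniqueness class.** Call a mild solution *$q$-admissible* if

$$\int_{t\le T,\,|z|\le1}e^{-\epsilon|x|^2}\Phi_q(\sigma(u)z)\,d\bar J<\infty\quad\text{a.s., for all }T,\epsilon>0.$$

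Condition (1.5) implies $q$-admissibility.

Apply (1.2) at $\xi=(t',0)$ with $t'$ large. It shows that every mild solution is $2$-admissible, and that $|\sigma(u)|+c^2\sigma(u)^2$ is a.s. integrable against $e^{-\epsilon|x|^2}$ on $[0,T]\times\mathbb R^d$. So admissibility is automatic if $d=1$, where we may take $q=2$, and also if $q=1$. It is automatic for $\alpha$-stable noise too, because for $\alpha<q$,

$$\int_{|z|\le1}\Phi_q(rz)\,\nu(dz)\le C\int_{|z|\le1}\Phi_2(rz)\,\nu(dz)+C|r|.$$

It thus suffices to show that two $q$-admissible mild solutions $u,u'$ agree.

**Uniqueness.** Take $\eta=1$ and $\varphi(y)=e^{-|y|^2/16}$. Put $H'=\sigma(u)-\sigma(u')$, and let $\tau_n$ be the first time at which

$$\int_0^t\!\!\int\varphi(y)\Big(|H'|+c^2H'^2+\int_{|z|\le1}\Phi_q(H'z)\,\nu(dz)\Big)dy\,ds$$

reaches $n$. Then $\tau_n\to\infty$. Put $H=H'1_{t\le\tau_n}$ and $h=\hat E|H|$. We have $|H|\le|p*(HL)|$. So Lemma 2.1 and (3.2) give, with $C$ independent of $k$,

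$$h(\xi)\le C_0^{k+1}\hat E\|H\|_{k+1}+C\,p*(h\Lambda)(\xi). \tag{5.2}$$

For large $k$, the factor $t^{k\kappa/q}$ in (3.2) removes the singularity of $p$. Hence

$$\big(ES_k((s,y),\xi)^q\big)^{1/q}\le\epsilon_ke^{-|x-y|^2/2}\le C_x\epsilon_k\varphi(y).$$

Split the atoms of $Q_{k+1}$ in $\|H\|_{k+1}$ according to whether $|Hz|\le1$ or $|Hz|>1$. Bound the $\ell^2$ norm of the first part by its $\ell^q$ norm, and that of the second by its $\ell^1$ norm. Bound the Gaussian part, if any, through its second moment. By the choice of $\tau_n$,

$$E\|H\|_{k+1}\le C_{x,n}\,\epsilon_k.$$

Since $\epsilon_k^{1/k}\to0$, letting $k\to\infty$ in (5.2) gives $h\le Cp*(h\Lambda)$.

We have $E\int\varphi h\,dt\,dy\le n$. Iterating the Lebesgue part of the last inequality therefore leaves a vanishing remainder, and gives

$$h\le C'p*(h\Lambda_1).$$

By (F3), this also holds at the large jumps. The compensation formula gives $\sum_{\rm large}\varphi(x_i)h(\xi_i)<\infty$ a.s., so $h(\xi_i)\le C_*e^{|x-x_i|^2/8}$. After $r$ iterations, $h(\xi)$ is thus at most $C_*$ times the $r$-th term of the convergent series (4.1). Hence $h=0$.

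Letting $n\to\infty$ gives $\sigma(u)=\sigma(u')$ a.s. at each point. The mild equation then gives $u=u'$. ∎

## 6. Detecting a Brownian spine

In Sections 6 and 7, $d\ge3$ and

$$\varepsilon=\frac1{2(d+1)(d+4)}.$$

Given a finite measure $\nu_0\le\nu$ on $(0,1)$, independent thinning of $J$ produces a Poisson process $\omega$ with intensity $\bar\omega=dt\,dx\,\nu_0(dz)$. To do this, we enlarge the filtration by independent marks that are revealed at the jump times.

The *spine* $\Sigma_{t,y}$ is the configuration $\{(t_i,X_{t_i},z_i)\}$. Here $X$ is a Brownian motion started from $y$ at time $t$, and $(t_i,z_i)$ is a Poisson process after time $t$ with intensity $ds\,z\,\nu_0(dz)$. These two are independent of each other and of everything else.

We construct an event that is very unlikely for $\omega$, but that the spine produces in a very short time.

**Proposition 6.1.** There is $\overline\theta=\overline\theta(d)$ with the following property. If $\Theta_+>\overline\theta$, then along some sequence $\delta\to0$ there are measures $\nu_0\le\nu$ and increasing events $E_B$, indexed by cubes $B\subset\mathbb R^d$, such that:

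(i) $\rho:=\int z\,\nu_0(dz)\le\delta^{-1-\varepsilon}$, and the total mass satisfies $|\nu_0|\le\delta^{-(1+\varepsilon)(1+d/2)}$;

(ii) $P(\omega\in E_B)\le\delta^2|B|$;

(iii) $P(\Sigma_{0,y}\in E_B)\ge P(X_s\in B\text{ for all }s\le\delta)-o(1)$, uniformly in $y$ and $B$.

The event $E_B$ depends only on the points in $[0,\delta]\times B$, and the family is covariant under spatial translations.

*Proof.* Let $K\ge256$ be a constant depending only on $d$, to be fixed in Step 4.

**Step 1: choice of jump sizes.** Put $\ell=z^{2/d}$ and $\mu(dz)=z^{1+2/d}\nu(dz)$ on $(0,1)$. Let $\lambda_0\le\varepsilon/12$ be a negative power of $2$. Divide the range $2^m\le\log_2(1/\ell)<2^{m+1}$ into intervals of length $V=\lambda_02^m$. If, for all large $m$, each of them had $\mu$-mass below $K/V$, we would have $\Theta_+\le2dK\lambda_0^{-2}$. We take this number as $\overline\theta$.

There are thus arbitrarily large integers $N$, and powers of two $V\in[\lambda_0N/2,2\lambda_0N]$, such that the range $\ell\in2^{-N}[2^{-6V},2^{-5V}]$ has $\mu$-mass at least $K/V$. Let $\nu_0$ be the multiple of $\nu$ restricted to this range for which $\mu_0=z^{1+2/d}\nu_0$ has mass exactly $K/V$.

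In Steps 2 and 3, measure both time and $\ell$ in units of $2^{-N}$. The pairs $(t_i,\ell_i)$ of the spine form a Poisson process $\Pi$ with intensity $dt\,\mu_0(d\ell)/\ell$. Define the *size* of a time-ordered chain of $r$ such pairs by

$$\ell(\gamma)=\prod_{i\le r}\ell_i\Big/\prod_{i<r}(t_{i+1}-t_i).$$

Joining two chains across a gap $\Delta$ gives a chain of size $\ell(\gamma')\ell(\gamma'')/\Delta$.

**Step 2: repeated doubling.** Choose $k=2^{j_*}\in[\log_2N,2\log_2N)$. Put $V_j=2^{-j}V$, and call the dyadic intervals of length $\delta_j=2^{-13V_j}$ *$j$-cells*. Note that $V_{j_*}\ge\lambda_0N/(4\log_2N)$, while $K^k$ is only polynomial in $N$.

Let $\Gamma_0$ consist of the single points. For $j<j_*$, let $\Gamma_{j+1}$ consist of the concatenations of two $\Gamma_j$-chains that lie in one $(j+1)$-cell and have size in $[2^{-6V_{j+1}},2^{-5V_{j+1}}]$. The allowed gaps form the interval

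$$\ell(\gamma')\ell(\gamma'')\,[2^{5V_{j+1}},2^{6V_{j+1}}]\subset[2^{-9.5V_j},2^{-7V_j}].$$

So $\delta_j\ll\Delta\ll\delta_{j+1}$, uniformly as $N\to\infty$.

Let $m_j$ be the expected sum of the sizes of the $\Gamma_j$-chains of $\Pi$, per unit time. Then $m_0=K/V$. The two halves of a $\Gamma_{j+1}$-chain lie in different $j$-cells, and different cells are independent. Fix the halves' positions within their cells and sum over pairs of cells. The result is a Riemann sum for $\int d\Delta/\Delta$, so

$$m_{j+1}=(\log2+o(1))\,V_{j+1}\,m_j^2,$$

uniformly in $j$. Hence $V_{j+1}m_{j+1}$ lies between $(V_jm_j)^2/8$ and $(V_jm_j)^2$. It follows that

$$(K/8)^{2^j}\le V_jm_j\le K^{2^j}. \tag{6.1}$$

We next check that these chains are isolated. The expected number of $\Gamma_j$-chains in a $(j+1)$-cell is at most

$$m_j2^{6V_j}\delta_{j+1}\le K^k2^{-V_{j_*}/2}=:e_*.$$

Let $e_j$ be the supremum, over $\gamma\in\Gamma_j$, of the probability that $\Pi\cup\gamma$ contains another $\Gamma_j$-chain in the cell of $\gamma$. Then $e_0\le e_*$ and $e_{j+1}\le2e_j+e_*$. So $e_{j_*}\le2ke_*\to0$.

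By Mecke's formula, the probability that a $j_*$-cell contains a chain from a given subfamily of $\Gamma_{j_*}$ is therefore at least half the expected number of such chains.

**Step 3: a long chain.** By (6.1), some range of sizes $[\ell_*,2\ell_*]$ contributes at least $m_{j_*}/V_{j_*}\ge(K/32)^k$ to $m_{j_*}$. Let $\Gamma'$ be the corresponding subfamily, and let $\lambda$ be its expected number of chains per unit time. Then

$$\tfrac12(K/32)^k\le\lambda\ell_*\le K^k,\qquad\lambda\delta_{j_*}\le1.$$

Choose a multiple $h$ of $\delta_{j_*}$ with $N\le\lambda h\le2N$. Then $\ell_*/2h\ge(K/128)^k$. Put $\delta=Nh$ and $n=kN$. Let $\Gamma$ consist of the $n$-chains formed by one $\Gamma'$-chain from each interval $[ih,(i+1)h)$, $0\le i<N$. It has three properties:

- $\Pi$ contains a $\Gamma$-chain with probability at least $1-Ne^{-N/2}$.
- The expected number of $\Gamma$-chains is $(\lambda h)^N\le4^n$.
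- Every $\Gamma$-chain has size at least $\ell_*^N/(2h)^{N-1}\ge\delta(K/256)^n$.

Also $2^{-N}\le1/\lambda\le\delta\le\ell_*\le1$. In the original units, this means $2^{-2N}\le\delta\le2^{-N}$. On the support of $\nu_0$ we have $\ell\ge2^{-N-6V}\ge\delta^{1+\varepsilon}$. Since $|\mu_0|\le1$, this proves (i).

**Step 4: the event.** Let $E_B$ be the event that the configuration contains an $n$-chain in $[0,\delta]\times B$ whose pairs $(t_i,\ell_i)$ form a $\Gamma$-chain, and whose energy satisfies

$$\mathcal E=\sum_{i<n}\frac{|x_{i+1}-x_i|^2}{t_{i+1}-t_i}\le2dn.$$

For a spine chain selected using $\Pi$ alone, $\mathcal E$ is chi-squared with $d(n-1)$ degrees of freedom. This proves (iii).

For (ii), take a first moment. Bound $1_{\mathcal E\le2dn}$ by $e^{dn-\mathcal E/2}$ and integrate the positions:

$$\begin{aligned}P(\omega\in E_B)&\le|B|\,(2\pi e^2)^{dn/2}\int_\Gamma\ell(\gamma)^{-d/2}\prod_idt_i\,z_i\,\nu_0(dz_i)\\&\le|B|\,\delta^{-d/2}\Big[4\,(512\pi e^2/K)^{d/2}\Big]^n.\end{aligned}$$

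Choose $K$ so that the bracket is at most $2^{-d-4}$. Since $n\ge N$ and $\delta\ge2^{-2N}$, (ii) follows. ∎

## 7. Nonexistence: proof of Theorem 3(b)

Let $u$ be a distributional solution with $\sigma(u)=u$. Fix $T$ and $\phi\in C_c^\infty(\mathbb R^d)$, and put $v=\phi u$. We show that

$$\int_0^Tu_t(\phi)\,dt=0\quad\text{a.s.} \tag{7.1}$$

Since $T$ is arbitrary and $u_t(\phi)$ is right-continuous, this gives $\langle u_0,\phi\rangle=0$, as required.

**Step 1: an a priori bound.** For smooth $f$, (1.3) gives

$$du_t(\phi f)=\langle v,\tfrac12\Delta f\rangle dt+\langle u,\nabla\phi\cdot\nabla f+\tfrac12f\Delta\phi\rangle dt+\int fv\,L(dt,dx). \tag{7.2}$$

By (1.2), the random variable $Y=\int_{t\le T,|z|\le1}\Phi_2(zv)\,d\bar J$ is a.s. finite. Take $f=e^{i\zeta\cdot x}$ and split the small jumps at $|zv|=1$. The Fourier transform of $v$ then satisfies

$$d\hat v=-\tfrac12|\zeta|^2\hat v\,dt+dA^\zeta+dM^\zeta.$$

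Here $A^\zeta$ has total variation at most $C_*(1+|\zeta|)$ on $[0,T]$. The local martingale $M^\zeta$ has predictable bracket dominated by a continuous increasing process that does not depend on $\zeta$.

The contribution of $A^\zeta$ to the norm of $\hat v(\cdot,\zeta)$ in $L^2(0,T)$ is at most $C_*$, by Young's inequality. After stopping, the contribution of $M^\zeta$ has a second moment bounded uniformly in $\zeta$. Integrating against $(1+|\zeta|^2)^{-(d+1)/2}d\zeta$ shows that $v\in L^2(0,T;H^{-(d+1)/2})$ a.s. Hence

$$\int_0^T\|P_sv(t)\|_{L^2}^2\,dt\le C_*\,s^{-(d+1)/2},\qquad0<s\le1. \tag{7.3}$$

**Step 2: a random test function.** Take $\delta$, $\nu_0$ and $\omega$ from Proposition 6.1, and put $\tilde\omega=\omega-\bar\omega$. Let $B$ be a centered cube of side $C\sqrt\delta$. Choose $C$ so that a Brownian motion started in $\frac12B$ stays in $B$ until time $\delta$ with probability at least $3/4$. For $a\in\mathbb R^d$ and $t\in[0,\delta]$, put

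$$F^a(t)=P(\omega\in E_{a+B}\mid\mathcal F_t),\qquad\chi^a(t,y)=P(\omega\cup\Sigma_{t,y}\in E_{a+B}\mid\mathcal F_t)-F^a(t).$$

These are deterministic functions of $t$, $y$ and the finite configuration of $\omega$ in $[0,t]\times(a+B)$. Let $D_{x,z}$ denote the change caused by adding the point $(t,x,z)$ to that configuration. It vanishes unless $x\in a+B$. In stochastic integrals we use left limits in $t$. Define

$$\chi=\frac1{|B|}\int\chi^a\,da,\qquad G(t,x,z)=\frac1{|B|}\int D_{x,z}F^a(t)\,da\in[0,1].$$

We need four properties.

*Boundary values.* Clearly $\chi(\delta,\cdot)=0$. By translation invariance, $\chi(0,\cdot)$ is a deterministic constant $\pi_\delta$. By (ii) and (iii), $\pi_\delta\ge2^{-d-1}$ for small $\delta$.

*Regularity.* Let $g(y)=e^{-|y|/\sqrt\delta}$. Conditioning on the first point of the spine gives

$$\chi^a(t,\cdot)=\int_0^{\delta-t}\rho e^{-\rho r}P_rg_r\,dr$$

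for functions $g_r$ with $0\le g_r\le Cg(\cdot-a)$. This bound holds because the spine has an effect only if it visits $a+B$. Since $|\nabla P_rg_r|\le Cr^{-1/2}g(\cdot-a)$, every configuration satisfies $0\le\chi^a\le Cg(\cdot-a)$ and $|\nabla\chi^a|\le C\sqrt\rho\,g(\cdot-a)$. Consequently, for $s\le\delta$,

$$\begin{gathered}0\le\chi\le C,\qquad|\nabla\chi|\le C\sqrt\rho,\\|D_{x,z}\chi|\le Cg(\cdot-x),\qquad|(1-P_s)D_{x,z}\chi|\le C\sqrt{s\rho}\,g(\cdot-x).\end{gathered} \tag{7.4}$$

*Smallness of $G$.* The martingale $F^a$ satisfies $E\int(D_{x,z}F^a)^2d\bar\omega\le P(\omega\in E_B)$. By Jensen's inequality and (ii),

$$E\int_{t\le\delta,\ x\in\operatorname{supp}\phi}G^2\,d\bar\omega\le C\delta^2. \tag{7.5}$$

*Dynamics.* The position $X_t$ and the configuration of $\omega\cup\Sigma$ in $a+B$ form a Markov process with bounded jump rates. It gains the point $(t,x,z)$ at rate $dx\,\nu_0(dz)$, and the point $(t,X_t,z)$ at rate $z\,\nu_0(dz)$. The function $\chi^a+F^a$ solves its backward equation, and $F^a$ solves the backward equation without the spine. Subtract these, evaluate along $\omega$, and average over $a$. In the sense of distributions in $y$, we get

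$$\begin{aligned}d\chi(t,y)={}&-\tfrac12\Delta\chi\,dt-\int z\,\big(D_{y,z}\chi(t,y)+G(t,y,z)\big)\nu_0(dz)\,dt\\&+\int D_{x,z}\chi(t,y)\,\tilde\omega(dt,dx,dz).\end{aligned} \tag{7.6}$$

**Step 3: integration by parts.** By (7.2), the map $f\mapsto u_t(\phi f)$ is a semimartingale in a negative Sobolev space. For $s>0$, the process $P_s\chi(t,\cdot)$ is smooth in space and has finite variation in time near $\operatorname{supp}\phi$. Apply the product rule to their pairing.

The Laplacian terms of (7.2) and (7.6) cancel. The covariation is

$$\int zv(t,x)\,(P_sD_{x,z}\chi)(t,x)\,d\omega.$$

Let $s\downarrow0$ with $\delta$ fixed. This is justified by (7.4), by $v\in L^1$, and by dominated convergence for stochastic integrals. In the limit, the compensator of the covariation cancels the drift term containing $D_{y,z}\chi(t,y)$.

Repeat the construction on each interval $(i\delta,(i+1)\delta]\subset[0,T]$ and sum. The boundary values of $\chi$ give

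$$\begin{aligned}-\pi_\delta\sum_iu_{i\delta}(\phi)={}&\int\langle u,\nabla\phi\cdot\nabla\chi+\tfrac12\chi\Delta\phi\rangle dt+\int\chi v\,dL+\int zv\,D_{x,z}\chi(t,x)\,d\tilde\omega\\&-\int zv\,G\,d\bar\omega+\int\langle v,D_{x,z}\chi\rangle\,d\tilde\omega.\end{aligned} \tag{7.7}$$

**Step 4: the right side is $o(1/\delta)$ in probability.** The first term is at most $C_*(1+\sqrt\rho)=o(1/\delta)$, by (i). The second and third terms are bounded in probability, because $\chi$ and $D\chi$ are bounded and $v$ satisfies (1.2). For the fourth,

$$\int|zv|\,G\,d\bar\omega\le Y+Y^{1/2}\Big(\int_{x\in\operatorname{supp}\phi}G^2d\bar\omega\Big)^{1/2},$$

which is bounded in probability by (7.5).

For the fifth term, take $s=\delta^{1+(d+4)\varepsilon}$ and write

$$\langle v,D\chi\rangle=\langle v,(1-P_s)D\chi\rangle+\langle P_sv,D\chi\rangle.$$

By (7.4) and (i),

$$\delta\int|\langle v,(1-P_s)D\chi\rangle|\,d\bar\omega\le C_*\,\delta^{1+d/2}|\nu_0|\sqrt{s\rho}\le C_*\,\delta^{\varepsilon/2}.$$

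By (7.3), (7.4) and Young's inequality,

$$\delta^2\int\langle P_sv,D\chi\rangle^2\,d\bar\omega\le C_*\,\delta^{2+d}|\nu_0|\,s^{-(d+1)/2}\le C_*\,\delta^{1/4-\varepsilon(d+2)/2}.$$

Both bounds tend to zero. By Lenglart's inequality, $\delta$ times the fifth term tends to zero in probability.

Multiply (7.7) by $\delta$ and let $\delta\to0$. Since $u_t(\phi)$ is càdlàg, the sums $\delta\sum_iu_{i\delta}(\phi)$ converge to $\int_0^Tu_t(\phi)\,dt$. Since $\pi_\delta\ge2^{-d-1}$, (7.1) follows. ∎

## 8. Completion of the proofs

**Necessity in Theorem 1.** Take $\sigma\equiv1$, so that $p((1,0)-\cdot)$ must satisfy (1.2).

- If $c\ne0$, then $p$ must be square integrable on $[0,1]\times\mathbb R^d$. This forces $d=1$.
- For large $|z|$, the set $\{t\le1,\ |z|p\ge1\}$ has volume at least $C^{-1}(\log|z|)^{d/2}$. If (L) fails, infinitely many terms of the last integral in (1.2) are therefore at least $1$.
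- If $d=2$ and $|z|\le1$, then $\int_0^1\!\int\Phi_2(zp)\,dx\,dt\ge z^2\int_{|z|}^1\frac{dt}{4\pi t}$. This gives (S).

Finally, let $d\ge3$ and $\Theta>0$. Then $\Theta_+>0$ for $L$ or for $-L$. By Theorem 3(b), for large $\beta$ there is no solution with $u_0=1$ for one of the coefficients $\sigma(u)=\pm\beta u$. ∎

**Proof of Corollary 4.** Take $\beta=1$ and $b=c=0$. Suppose $\Theta<\underline\theta$, and let $u$ be the solution of Section 5 with $\sigma(u)=u$ and $u_0=1$. The jumps are bounded, so $EU<\infty$. By (5.1), the Picard series converges in $L^1$ and its compensated integrals are true martingales.

Conditioning on the jumps of size at least $a$ therefore deletes the smaller jumps from each term, as in (F1) and (F2). After time reversal, $Z^a_1$ is this conditional expectation of $u(1,0)$. So the martingale is uniformly integrable, and $EZ_1=1$.

Now suppose $\Theta>\overline\theta$, and let $B$ be the centered unit cube. Take $a$ below the support of $\nu_0$. By Mecke's formula, under the measure $Z_1^a\,dP$ the thinned process on $[0,1]\times\mathbb R^d$ has the law of $\omega\cup\Sigma_{0,0}$. Fatou's lemma and Proposition 6.1(iii) give

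$$E[Z_1;\ \omega\notin E_B]\le P(\Sigma_{0,0}\notin E_B)\to0\qquad(\delta\to0).$$

Also $P(\omega\in E_B)\le\delta^2\to0$, and $Z_1$ is integrable. Hence $EZ_1=0$. ∎
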